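\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim1}{Claim 1}
\newtheorem*{claim2}{Claim 2}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}

\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cont}{2^{\aleph_0}}

\title[Universal Boolean Algebras at $\aleph_1$]{Universal Boolean Algebras at $\aleph_1$ and the Continuum Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in ZFC that the continuum hypothesis is equivalent to the existence of a universal Boolean algebra of size $\aleph_1$. It is also equivalent to the existence of a compact space of weight $\aleph_1$ that maps onto every such space, and to the existence of an isometrically universal Banach space of density $\aleph_1$. When the continuum hypothesis fails, every jointly universal family for any of these classes has at least $\cont$ members.

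We construct continuum-many superatomic Boolean algebras of size $\aleph_1$, each of which records a set of finite graphs of large girth along the countable ordinals. We then show that a Banach space of density $\aleph_1$ contains nearly isometric copies of at most $\aleph_1$-many of the associated spaces of continuous functions. No guessing principle is used.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, Boolean algebras have $0\neq 1$, compact spaces are Hausdorff and non-empty, and Banach spaces are real. The {\em distortion} of a linear embedding $T$ is $\|T\|\,\|T^{-1}\|$. An {\em interval} is a set of ordinals $[\alpha,\beta)$ with $\alpha\leq\beta\leq\omega_1$. We identify sets with their characteristic functions, and $|\mu|$ denotes the variation of a finitely additive signed measure $\mu$.

Fix a class of structures and a notion of embedding. A family of structures of size $\lambda$ from the class is {\em jointly universal at $\lambda$} if each structure of size $\lambda$ in the class embeds into some member of the family, and a structure is {\em universal} if it forms such a family by itself. For Banach spaces size means density. For compact spaces it means weight, and embeddings are replaced by continuous surjections in the opposite direction. Under the continuum hypothesis (CH) universal objects at $\aleph_1$ are plentiful. In particular Parovi\v{c}enko showed in \cite{Par} that every Boolean algebra of size at most $\aleph_1$ embeds into $\mathcal{P}(\omega)/\mathrm{fin}$, which under CH yields a universal Boolean algebra, a universal compact space and an isometrically universal Banach space. The problem is to determine for which classes such assumptions on cardinal arithmetic are necessary.

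For many classes they are not. Shelah proved that the failure of CH is consistent with a universal linear order at $\aleph_1$ in \cite{Sh100}, and with a universal graph in \cite{Sh175a}. Mekler extended the latter result to other relational classes in \cite{Mekler}, and D\v{z}amonja and Shelah obtained small jointly universal families for a wider range of classes in \cite{DS}. For graphs the same can be done at the successor of a singular strong limit cardinal. Davis \cite{Davis} builds a model with $2^{\aleph_{\omega_1}}=\aleph_{\omega_1+3}$ and a jointly universal family of $\aleph_{\omega_1+2}$ graphs at $\aleph_{\omega_1+1}$, and Po\'or and Shelah \cite{PS} obtain a single universal graph at the successor of a larger singular cardinal.

In the other direction, Kojman and Shelah proved in \cite{KS} that there is no universal linear order or Boolean algebra at a regular $\lambda$ with $\aleph_1<\lambda<\cont$, and Shelah and Usvyatsov carried this over to isometric embeddings of Banach spaces in \cite{SU}. These arguments depend on club guessing, which ZFC does not provide at $\aleph_1$, and for linear orders the conclusion can fail there. The paper \cite{KS} also presents a specially constructed theory with no universal model at $\aleph_1$ unless CH holds. For Boolean algebras, compact spaces and Banach spaces, non-existence at $\aleph_1$ was known in particular forcing extensions; see Brech and Koszmider \cite{BK}, D\v{z}amonja \cite{Dz} and the survey \cite{Kosz}. To our knowledge it has remained open whether some other model of $\neg$CH could have a universal object for these classes, or at least a small jointly universal family. We will show that none can.

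\begin{theorem} \label{main}
  The following are equivalent.
  \begin{enumerate}[(a)]
    \item The continuum hypothesis.
    \item Some Boolean algebra of size $\aleph_1$ contains a copy of every Boolean algebra of size at most $\aleph_1$.
    \item Some compact space of weight $\aleph_1$ maps continuously onto every compact space of weight at most $\aleph_1$.
    \item Some continuum of weight $\aleph_1$ maps continuously onto every continuum of weight at most $\aleph_1$.
    \item Some Banach space of density $\aleph_1$ contains a linearly isometric copy of every Banach space of density at most $\aleph_1$.
    \item Some Banach space of density $\aleph_1$ contains a copy with distortion at most $1.005$ of every Banach space of density at most $\aleph_1$.
    \item Some Banach lattice of density $\aleph_1$ contains a lattice-isomorphic copy of $C(K)$ for every compact $K$ of weight at most $\aleph_1$.
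  \end{enumerate}
  Each of (b)--(g) remains equivalent to (a) when the single object is replaced by a jointly universal family of fewer than $\cont$ objects.
\end{theorem}

Thus the analogue for Boolean algebras of Shelah's theorems on linear orders and graphs at $\aleph_1$ is false. The substance of Theorem \ref{main} lies in the following statement, which makes no assumption about the size of the continuum.

\begin{theorem} \label{family}
  There are superatomic Boolean algebras $\B_A$ of size $\aleph_1$, one for each non-empty $A\subseteq\omega$, whose Stone spaces $K_A$ have the following property. If $Y$ is a Banach space of density at most $\aleph_1$ then there are at most $\aleph_1$-many $A$ such that $C(K_A)$ embeds into $Y$ with distortion at most $1.005$.
\end{theorem}

In section \ref{algebras} we fix a sequence of finite graphs $G_n$, none of which contains a large portion of another, and define $\B_A$. For each pair $\sigma<\delta$ of countable limit ordinals the algebra has four distinguished elements. These record every way of laying out a graph $G_n$ with $n\in A$ on the ordinals below $\delta$. There are only countably many layouts, and listing all of them is our substitute for club guessing.

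In section \ref{operators} we consider an embedding of $C(K_A)$ into $Y$ and show that the ordinals used in a layout can be read off from $Y$, up to a club and a small error. The idea of invariants that embeddings preserve modulo a club is due to Kojman and Shelah \cite{KS}. Our invariant is the first level at which a witness appears, and resembles the one Shelah uses for parametrised equivalence relations in \cite[\S 2]{Sh457}.

In section \ref{comparison} we suppose that embeddings of $C(K_A)$ and $C(K_B)$ nearly agree on one suitable quadruple of distinguished elements. By choosing a layout that is widely spaced with respect to both of the associated clubs, we show that $A=B$. The theorems then follow by counting in section \ref{families}.

\section{Layouts of graphs and the definition of $\B_A$} \label{algebras}

\subsection{A sequence of finite graphs}

We will use the theorem of Erd\H{o}s \cite{Erdos} that there are finite graphs whose girth and chromatic number are both as large as we please.

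\begin{lemma} \label{graphs}
  There are finite graphs $G_n=(v_n,E_n)$ for $n<\omega$, with vertex set $v_n=\{0,\dots,v_n-1\}$ and $E_n\neq\emptyset$, such that whenever $m\neq n$, every injective partial function from $v_n$ to $v_m$ sends at most $|E_n|/4$ edges of $G_n$ to edges of $G_m$.
\end{lemma}

\begin{proof}
  A finite graph of chromatic number at least $9$ has a subgraph of minimum degree at least $8$, which has at least four times as many edges as vertices. Using Erd\H{o}s's theorem and taking disjoint copies of such subgraphs, we can recursively choose $G_n$ so that $|E_n|\geq 4v_n>0$ and, for all $m<n$, we have $|E_n|\geq 4|E_m|$ and the girth of $G_n$ exceeds $v_m$.

  Now take an injective partial function from $v_n$ to $v_m$. If $m<n$ then it sends at most $|E_m|\leq|E_n|/4$ edges to edges. If $m>n$ then $G_m$ has no cycle of length at most $v_n$, so the edges of $G_n$ that are sent to edges form a forest. There are thus fewer than $v_n\leq|E_n|/4$ of them.
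\end{proof}

Fix such graphs for the rest of the paper. A vertex $a$ will be represented by two ordinals, with indices $2a$ and $2a+1$, so an edge is represented by four. For an edge $e=\{a,b\}$ with $a<b$ define
$$j(e,0):=2a,\quad j(e,1):=2a+1,\quad j(e,2):=2b,\quad j(e,3):=2b+1.$$

\begin{definition}
  Let $\sigma<\delta$ be countable limit ordinals. A {\em $(\sigma,\delta)$-layout} is a triple $(n,\langle I_e\mid e\in E_n\rangle,\langle\xi_j\mid j<2v_n\rangle)$ such that:
  \begin{itemize}
    \item $n<\omega$.
    \item The $I_e$ are pairwise disjoint non-empty intervals with endpoints below $\sigma$.
    \item $\langle\xi_j\mid j<2v_n\rangle$ is a strictly increasing sequence from $[\sigma,\delta)$.
  \end{itemize}
  We call $n$ the {\em type} of the layout.
\end{definition}

For given $\sigma$ and $\delta$ there are layouts of every type, and there are countably many layouts altogether.

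\subsection{Defining the algebra $\B_A$}

The algebra will consist of subsets of $\Omega:=\omega\times\omega_1\times\omega_1$. A {\em box} is a set $\{k\}\times I\times J$ where $k<\omega$ and $I$ and $J$ are intervals. In particular every singleton is a box, as is the {\em block} $P_k:=\{k\}\times\omega_1\times\omega_1$.

Fix infinite sets $S_{\sigma,\delta}\subseteq\omega$, indexed by the pairs $\sigma<\delta$ of countable limit ordinals, such that distinct pairs give sets with finite intersection. Define $y_{\sigma,\delta}:=\bigcup\{P_k\mid k\in S_{\sigma,\delta}\}$.

Let $A\subseteq\omega$ be non-empty. For each pair $\sigma<\delta$ fix a surjection
$$k\mapsto(n^k,\langle I^k_e\mid e\in E_{n^k}\rangle,\langle\xi^k_j\mid j<2v_{n^k}\rangle)$$
from $S_{\sigma,\delta}$ onto the set of $(\sigma,\delta)$-layouts whose type is in $A$. We suppress the dependence on $A$, $\sigma$ and $\delta$ where it is clear from the context.

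\begin{definition}
  Let $R:=\{(k,e)\mid k\in S_{\sigma,\delta},\ e\in E_{n^k}\}$. For $r=(k,e)\in R$ and $c<4$ we define
  \begin{itemize}
    \item the {\em cell} $C_r:=\{k\}\times I^k_e\times\omega_1$,
    \item the {\em threshold} $\tau^c(r):=\xi^k_{j(e,c)}$,
    \item the box $D^c_r:=\{k\}\times I^k_e\times[\tau^c(r),\delta)\subseteq C_r$,
  \end{itemize}
  and we put $x^{A,c}_{\sigma,\delta}:=\bigcup_{r\in R}D^c_r$.

  The algebra $\B_A$ is the subalgebra of $\mathcal{P}(\Omega)$ generated by the boxes together with all of the sets $y_{\sigma,\delta}$ and $x^{A,c}_{\sigma,\delta}$. Its Stone space is $K_A$, and $X_A$ is the closed linear span of $\B_A$ in $\ell_\infty(\Omega)$.
\end{definition}

For fixed $\sigma$ and $\delta$ the cells are pairwise disjoint and each block contains only finitely many of them. Clearly $|\B_A|=\aleph_1$ and $X_A$ is isometric to $C(K_A)$ as a Banach lattice. A functional on $X_A$ restricts to a finitely additive signed measure $\mu$ on $\B_A$, and its norm is $|\mu|(\Omega)$.

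\begin{lemma} \label{superatomic}
  The algebra $\B_A$ is superatomic.
\end{lemma}

\begin{proof}
  We show that $K_A$ is scattered. Each generator meets $P_k$ in a finite union of boxes, so the clopen subset of $K_A$ given by $P_k$ is homeomorphic to the scattered space $(\omega_1+1)^2$. The rest of $K_A$ is the Stone space of the quotient of $\B_A$ by the ideal generated by the blocks. In this quotient the boxes vanish, the $y_{\sigma,\delta}$ are pairwise disjoint, and there are only finitely many elements below each $y_{\sigma,\delta}$. So the quotient is generated by its atoms, and its Stone space is the one-point compactification of a discrete set.
\end{proof}

\section{Properties of tight operators} \label{operators}

We fix the following for this section and the next.

\begin{setting} \label{setting}
  Let $\eps:=1/200$. Let $Y$ be a Banach space of density at most $\aleph_1$, and $K$ the closed unit ball of $Y^*$ with the weak$^*$ topology. Let $\langle z_\alpha\mid\alpha<\omega_1\rangle$ enumerate a norm-dense subset of $Y$ and $\langle\varphi_\alpha\mid\alpha<\omega_1\rangle$ a dense subset of $K$, with repetitions allowed.
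\end{setting}

For $\gamma\leq\omega_1$ we call a subset of $K$ {\em $\gamma$-basic} if it is a finite intersection of sets $\{\varphi\in K\mid q<\varphi(z_\alpha)<q'\}$ with $\alpha<\gamma$ and $q,q'$ rational. The $\omega_1$-basic sets form a base for $K$, which is why $K$ has a dense subset of size at most $\aleph_1$. It is important that the two enumerations are chosen before any embedding into $Y$.

\subsection{Reflection}

We need less than a nearly isometric embedding, and it will be useful later to isolate what we do need.

\begin{definition}
  A linear operator $T:X_A\rightarrow Y$ is {\em tight} if $\|T\|\leq 1$ and $\|T\{p\}\|>1-\eps$ for every $p\in\Omega$. For $\varphi\in K$ we write $\mu_\varphi$ for the measure on $\B_A$ given by $\mu_\varphi(b):=\varphi(Tb)$.
\end{definition}

Since $1/1.005>1-\eps$, an embedding with distortion at most $1.005$ becomes tight when it is scaled to have norm $1$. We always have $|\mu_\varphi|(\Omega)\leq 1$, and we will often use the following consequence.
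\begin{equation} \label{mass}
  \mbox{If }b\subseteq b'\mbox{ then }\mu_\varphi(b')\geq\mu_\varphi(b)-|\mu_\varphi|(\Omega\setminus b)\geq 2\mu_\varphi(b)-1.
\end{equation}

For each tight $T$ choose a continuous increasing chain $\langle M_\gamma\mid\gamma<\omega_1\rangle$ of countable elementary submodels of $H_\chi$, for some large regular $\chi$, with $\gamma\in M_{\gamma+1}$ for all $\gamma$. We require that $M_0$ contains $T$, the objects of Setting \ref{setting}, and $\B_A$ with its indexed family of generators. Then
$$\Gamma_T:=\{\gamma<\omega_1\mid M_\gamma\cap\omega_1=\gamma\}$$
is a club of limit ordinals.

\begin{lemma} \label{reflection}
  Let $T:X_A\rightarrow Y$ be tight and $\gamma\in\Gamma_T$.
  \begin{enumerate}[(a)]
    \item Every $\gamma$-basic set belongs to $M_\gamma$. Every non-empty open subset of $K$ that belongs to $M_\gamma$ contains $\varphi_\alpha$ for some $\alpha<\gamma$.
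    \item Given $b\in\B_A\cap M_\gamma$, $\varphi\in K$ and $\eta>0$, there is a $\gamma$-basic set $W\ni\varphi$ such that $|\mu_\psi(b)-\mu_\varphi(b)|<\eta$ for all $\psi\in W$.
    \item If $\alpha<\gamma\leq\beta<\omega_1$ and $k<\omega$ then $|\mu_{\varphi_\alpha}|(\{k\}\times\omega_1\times[\gamma,\beta))=0$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  \begin{enumerate}[(a)]
    \item This is immediate from elementarity and the density of the $\varphi_\alpha$.
    \item We have $Tb\in M_\gamma$, so $\|Tb-z_\alpha\|<\eta/3$ for some $\alpha<\gamma$. Take rationals $q<\varphi(z_\alpha)<q'$ with $q'-q<\eta/3$ and let $W:=\{\psi\in K\mid q<\psi(z_\alpha)<q'\}$.
    \item The function $\beta\mapsto|\mu_{\varphi_\alpha}|(\{k\}\times\omega_1\times[0,\beta))$ from $\omega_1$ to $[0,1]$ is non-decreasing, so it is constant from some point on. It belongs to $M_\gamma$, so there is such a point below $\gamma$. \qedhere
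  \end{enumerate}
\end{proof}

The next lemma is the reason for taking the sets $S_{\sigma,\delta}$ almost disjoint. It says that a functional enumerated before stage $\delta$ can give mass to $x^{A,c}_{\sigma,\delta}$ only through the individual cells.

\begin{lemma} \label{additive}
  Let $T:X_A\rightarrow Y$ be tight, $\sigma<\delta$ members of $\Gamma_T$, $\alpha<\delta$ and $c<4$. Then
  $$\mu_{\varphi_\alpha}(x^{A,c}_{\sigma,\delta})=\sum_{r\in R}\mu_{\varphi_\alpha}(D^c_r),$$
  and the sum converges absolutely.
\end{lemma}

\begin{proof}
  Write $\mu:=\mu_{\varphi_\alpha}$. For each pair $\sigma'<\delta'$ of countable limit ordinals define
  $$t(\sigma',\delta'):=\lim_{m\rightarrow\infty}|\mu|\Big(y_{\sigma',\delta'}\setminus\bigcup_{k<m}P_k\Big).$$
  For any finitely many pairs, the sets measured here are pairwise disjoint once $m$ is large, so the corresponding values of $t$ have sum at most $1$. Hence the set of pairs at which $t$ is non-zero is countable. This set is a member of $M_\delta$ and therefore a subset of it, so $t(\sigma,\delta)=0$.

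  Now $x^{A,c}_{\sigma,\delta}\subseteq y_{\sigma,\delta}$, so $\mu(x^{A,c}_{\sigma,\delta})$ is the limit of $\mu(x^{A,c}_{\sigma,\delta}\cap\bigcup_{k<m}P_k)$. The latter is the finite sum of the $\mu(D^c_{(k,e)})$ with $k<m$. The convergence is absolute because the $D^c_r$ are pairwise disjoint.
\end{proof}

\subsection{Recovering the thresholds}

We now define two quantities. The first depends only on $Y$ and its enumerations, while the second depends on $T$ and the layouts.

\begin{definition}
  Let $T:X_A\rightarrow Y$ be tight, $\sigma<\delta$ members of $\Gamma_T$, and $\varphi\in K$.

  For $z\in Y$ and $\sigma\leq\gamma<\omega_1$ define
  $$H_\sigma(\varphi,z,\gamma):=\inf_W\ \sup\{\varphi_\alpha(z)\mid\alpha<\gamma,\ \varphi_\alpha\in W\},$$
  where $W$ ranges over the $\sigma$-basic sets containing $\varphi$.

  The {\em $\varphi$-weight} of a set $F\subseteq R$ is $\sum_{r\in F}|\mu_\varphi|(C_r)$. For $c<4$ we write $w^c_\varphi(\gamma)$ for the $\varphi$-weight of $\{r\in R\mid\tau^c(r)<\gamma\}$.
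\end{definition}

By Lemma \ref{reflection}(a) each supremum is taken over a non-empty set. It is clear that $H_\sigma(\varphi,z,\gamma)$ is non-decreasing in $\gamma$ and that
\begin{equation} \label{lipschitz}
  |H_\sigma(\varphi,z,\gamma)-H_\sigma(\varphi,z',\gamma)|\leq\|z-z'\|.
\end{equation}
The cells are disjoint, so the $\varphi$-weight of $R$ is at most $1$.

\begin{lemma} \label{reading}
  Let $T:X_A\rightarrow Y$ be tight, $\sigma\leq\gamma<\delta$ members of $\Gamma_T$, $c<4$ and $x:=x^{A,c}_{\sigma,\delta}$. Let $\varphi=\varphi_\alpha$ for some $\alpha<\delta$, and suppose $\mu_\varphi(x)>1-\theta$. Then
  $$w^c_\varphi(\gamma)-3\theta\leq H_\sigma(\varphi,Tx,\gamma)\leq w^c_\varphi(\gamma)+2\theta.$$
\end{lemma}

\begin{proof}
  Write $\mu:=\mu_\varphi$, $w:=w^c_\varphi(\gamma)$ and $H:=H_\sigma(\varphi,Tx,\gamma)$. Use Lemma \ref{additive} to find a finite $F\subseteq R$ with $\sum_{r\in F}\mu(D^c_r)>1-\theta$. Split it into $F_0:=\{r\in F\mid\tau^c(r)<\gamma\}$ and $F_1:=F\setminus F_0$, and for $l<2$ define
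  $$D_l:=\bigcup_{r\in F_l}D^c_r,\qquad a_l:=\mu(D_l).$$
  Also define $C:=\bigcup_{r\in F_1}C_r$ and $d:=1-a_0-a_1$, so $0\leq d<\theta$. The intervals $I^k_e$ have endpoints below $\sigma$, so $C\in M_\sigma$.

  The cells counted by $w$ cover $D_0$ and are disjoint from $D_1$, which gives
  \begin{equation} \label{weight}
    a_0\leq w\leq 1-a_1=a_0+d.
  \end{equation}
  The set $C\setminus D_1$ is disjoint from $D_0\cup D_1$ and so has $|\mu|$-measure at most $d$. Therefore
  \begin{equation} \label{cell}
    \mu(C)\geq a_1-d.
  \end{equation}
  Finally, consider $\nu=\mu_{\varphi_{\alpha'}}$ for any $\alpha'<\gamma$. We have $x\cap C=D_1$, and $|\nu|(D_1)=0$ by Lemma \ref{reflection}(c), so
  \begin{equation} \label{early}
    |\nu|(x)\leq 1-|\nu|(C)\leq 1-\nu(C).
  \end{equation}

  For the upper bound, let $\eta>0$. By Lemma \ref{reflection}(b) and (\ref{cell}) there is a $\sigma$-basic $W\ni\varphi$ such that $\mu_\psi(C)>a_1-d-\eta$ for all $\psi\in W$. Then (\ref{early}) gives
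  $$H\leq 1-a_1+d+\eta=a_0+2d+\eta.$$
  As $\eta$ was arbitrary, (\ref{weight}) yields $H\leq w+2\theta$.

  For the lower bound, we are given a $\sigma$-basic $W\ni\varphi$ and $\eta>0$. Take rationals $q_0\in(a_0-\eta,a_0)$ and $q_1\in(a_1-d-\eta,a_1-d)$. For $\beta<\omega_1$ define
  $$Q_\beta:=\bigcup_{r=(k,e)\in F_0}\{k\}\times I^k_e\times\{t\mid\tau^c(r)\leq t<\beta\}.$$
  This uses finitely many ordinal parameters, all below $\gamma$, so the function $\beta\mapsto Q_\beta$ is in $M_\gamma$. We have $Q_\delta=D_0$, so $\alpha$ and $\delta$ witness the statement
  $$\exists\alpha',\beta<\omega_1:\quad\varphi_{\alpha'}\in W,\quad\mu_{\varphi_{\alpha'}}(Q_\beta)>q_0,\quad\mu_{\varphi_{\alpha'}}(C)>q_1.$$
  By elementarity there are witnesses $\alpha',\beta<\gamma$; write $\nu:=\mu_{\varphi_{\alpha'}}$. Since $\beta<\delta$ we have $Q_\beta\subseteq x$, and then (\ref{early}) gives
  $$\nu(x)\geq 2\nu(Q_\beta)-|\nu|(x)>2q_0+q_1-1>a_0-2d-3\eta.$$
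  As $W$ and $\eta$ were arbitrary, we get $H\geq a_0-2d$, and by (\ref{weight}) this is at least $w-3\theta$.
\end{proof}

\section{Comparison of two operators} \label{comparison}

The function $H_\sigma$ is the same for all operators into $Y$, so Lemma \ref{reading} lets us transfer information about thresholds from one operator to another. For a single edge of a layout this will produce cells on the other side whose thresholds are in about the same places. We must also ensure that the cells found for different edges tend to lie in the same block, and this is the purpose of the second co-ordinate of $\Omega$.

\begin{proposition} \label{compare}
  Let $T:X_A\rightarrow Y$ and $T':X_B\rightarrow Y$ be tight, and let $\sigma<\delta<\omega_1$ be limit points of both $\Gamma_T$ and $\Gamma_{T'}$. Suppose that
  $$\|Tx^{A,c}_{\sigma,\delta}-T'x^{B,c}_{\sigma,\delta}\|<\eps$$
  for all $c<4$. Then $A=B$.
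\end{proposition}

\begin{proof}
  Suppose not; by symmetry we may take $n\in A\setminus B$. We drop the subscripts $\sigma$ and $\delta$, and use unprimed symbols for objects associated with $A$ and $T$ and primed symbols for those associated with $B$ and $T'$. Thus $x^c:=x^{A,c}_{\sigma,\delta}$ and $x'^c:=x^{B,c}_{\sigma,\delta}$. The models $M_\gamma$ will always be those chosen for $T$.

  We begin by choosing a layout of type $n$. Take $\rho\in\Gamma_T$ with $\min\Gamma_{T'}\leq\rho<\sigma$, and take pairwise disjoint non-empty intervals $I_e$ for $e\in E_n$ with endpoints in $\Gamma_T\cap[\rho,\sigma)$. Both clubs are unbounded in $\delta$, so we can also choose
  $$\sigma<\beta_0<\xi_0<\zeta_0<\beta_1<\xi_1<\zeta_1<\dots<\beta_{2v_n}<\delta$$
  with every $\beta_j$ in $\Gamma_{T'}$ and every $\xi_j$ and $\zeta_j$ in $\Gamma_T$. Define $J_j:=[\beta_j,\beta_{j+1})$ for $j<2v_n$. Since $n\in A$, the construction of $\B_A$ assigned the layout $(n,\langle I_e\rangle,\langle\xi_j\rangle)$ to some $i\in S$.

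  Let $e\in E_n$. We say that $r\in R'$ {\em matches} $e$ if $\tau'^c(r)\in J_{j(e,c)}$ for all $c<4$. We say that $\varphi\in K$ {\em represents} $e$ if $\varphi=\varphi_\alpha$ for some $\alpha<\delta$ and there is
  $$p\in\{i\}\times I_e\times[\beta_{2v_n},\delta)$$
  with $\mu_\varphi(\{p\})>1-\eps$. Such a $p$ lies in the cell $C_{(i,e)}$ and in each $x^c$. So by (\ref{mass}) and our hypothesis, if $\varphi$ represents $e$ then for all $c<4$ we have
  \begin{equation} \label{large}
    \mu_\varphi(x^c)>1-2\eps,\qquad\mu'_\varphi(x'^c)>1-3\eps.
  \end{equation}

  \begin{claim1}
    Let $\varphi$ represent $e$. Then the set of $r\in R'$ that match $e$ has $\varphi$-weight greater than $1-116\eps$.
  \end{claim1}

  \begin{proof}
    Fix $c<4$ and let $j:=j(e,c)$. We have $\tau^c((i,e))=\xi_j$ and $|\mu_\varphi|(C_{(i,e)})>1-\eps$, so $w^c_\varphi(\xi_j)<\eps$ and $w^c_\varphi(\zeta_j)>1-\eps$. By (\ref{large}) we can apply Lemma \ref{reading} to $T$ with $\theta=2\eps$, obtaining
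    $$H(\varphi,Tx^c,\xi_j)<5\eps,\qquad H(\varphi,Tx^c,\zeta_j)>1-7\eps.$$
    Now $\beta_j<\xi_j$ and $\zeta_j<\beta_{j+1}$, so the monotonicity of $H$ and (\ref{lipschitz}) give
    $$H(\varphi,T'x'^c,\beta_j)<6\eps,\qquad H(\varphi,T'x'^c,\beta_{j+1})>1-8\eps.$$
    Applying Lemma \ref{reading} to $T'$ with $\theta=3\eps$ then yields
    $$w'^c_\varphi(\beta_j)<15\eps,\qquad w'^c_\varphi(\beta_{j+1})>1-14\eps.$$
    Hence $\{r\in R'\mid\tau'^c(r)\in J_j\}$ has $\varphi$-weight greater than $1-29\eps$. The whole of $R'$ has $\varphi$-weight at most $1$, so the intersection of these four sets has $\varphi$-weight greater than $1-116\eps$.
  \end{proof}

  \begin{claim2}
    There are a finite set $Z\subseteq S$ and reals $u_k\geq 0$ for $k\in Z$, with $1-6\eps<\sum_{k\in Z}u_k\leq 1$, such that every $e\in E_n$ is represented by some $\varphi$ satisfying
    \begin{equation} \label{close}
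      \sum_{k\in Z}\big|\,|\mu'_\varphi(P_k)|-u_k\,\big|<\eps.
    \end{equation}
  \end{claim2}

  \begin{proof}
    Fix any $e_0\in E_n$ and any point $(i,s_0,t_0)$ with $s_0\in I_{e_0}$ and $t_0\in[\beta_{2v_n},\delta)$. The set of $\psi\in K$ with $\mu_\psi(\{(i,s_0,t_0)\})>1-\eps$ is open, is non-empty because $T$ is tight, and belongs to $M_\delta$. By Lemma \ref{reflection}(a) it contains some $\psi=\varphi_\alpha$ with $\alpha<\delta$, and this $\psi$ represents $e_0$.

    By (\ref{large}) and Lemma \ref{additive} for $T'$, some finite union of the boxes $D'^0_r$ has $\mu'_\psi$-measure greater than $1-3\eps$. Take a finite $Z\subseteq S$ such that these boxes lie in $\bigcup_{k\in Z}P_k$. By (\ref{mass}) this union of blocks has $\mu'_\psi$-measure greater than $1-6\eps$, so the numbers $u_k:=|\mu'_\psi(P_k)|$ have a sum of the required size.

    Apply Lemma \ref{reflection}(b) to $T'$ and the blocks $P_k$ for $k\in Z$, at the ordinal $\min\Gamma_{T'}$. This gives a $(\min\Gamma_{T'})$-basic set $W\ni\psi$ all of whose members satisfy (\ref{close}). The set $W$ is also $\rho$-basic, so it belongs to the model $M_\rho$ for $T$. Hence so does
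    $$L:=\{(s,t)\in\omega_1\times\omega_1\mid\exists\varphi\in W:\mu_\varphi(\{(i,s,t)\})>1-\eps\}.$$
    Write $L_s:=\{t\mid(s,t)\in L\}$ and $L^*:=\{s\mid L_s\mbox{ is uncountable}\}$. The functional $\psi$ witnesses that $(s_0,t_0)\in L$, and we have $\rho\leq s_0<\sigma<t_0$. The set $L_{s_0}$ belongs to $M_\sigma$ and contains $t_0\notin M_\sigma$, so it is uncountable. Thus $L^*$ belongs to $M_\rho$ and contains $s_0\notin M_\rho$, so it too is uncountable.

    Now we are given $e\in E_n$, say with $I_e=[\gamma,\gamma')$. Both $\gamma$ and $L^*$ are in $M_{\gamma'}$, so by elementarity there is $s\in L^*\cap I_e$. Similarly $\beta_{2v_n}$ and $L_s$ are in $M_\delta$, so there is $t\in L_s\cap[\beta_{2v_n},\delta)$. Then
    $$\{\varphi\in W\mid\mu_\varphi(\{(i,s,t)\})>1-\eps\}$$
    is a non-empty open set belonging to $M_\delta$, so it contains $\varphi_{\alpha'}$ for some $\alpha'<\delta$. This functional represents $e$ and satisfies (\ref{close}).
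  \end{proof}

  Fix $Z$ and the $u_k$ from Claim 2. For $e\in E_n$ let $Z_e$ be the set of $k\in Z$ such that some $(k,e')\in R'$ matches $e$. Take $\varphi$ that represents $e$ and satisfies (\ref{close}). The blocks $P_k$ for $k\in Z\setminus Z_e$ are disjoint from all cells $C'_r$ such that $r$ matches $e$, so by Claim 1 their union has $|\mu'_\varphi|$-measure less than $116\eps$. By (\ref{close}) we get $\sum_{k\in Z\setminus Z_e}u_k<117\eps$, and therefore
  $$\sum_{k\in Z_e}u_k>1-123\eps>\frac{1}{4}.$$
  Summing over $e\in E_n$ gives
  $$\sum_{k\in Z}u_k\cdot|\{e\in E_n\mid k\in Z_e\}|>\frac{|E_n|}{4}.$$
  Since $\sum_{k\in Z}u_k\leq 1$, we can fix $k\in Z$ that belongs to $Z_e$ for more than $|E_n|/4$ edges $e$.

  Let $(m,\langle I'_{e'}\rangle,\langle\xi'_j\rangle)$ be the layout assigned to $k$ in the construction of $\B_B$. Then $m\in B$, so $m\neq n$. Define a partial function $h$ from $v_n$ to $v_m$ by
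  $$h(a)=a'\quad\mbox{iff}\quad\xi'_{2a'}\in J_{2a}\mbox{ and }\xi'_{2a'+1}\in J_{2a+1}.$$
  This is a function: if $a'<a''$ both qualified for $a$ then we would have $\xi'_{2a''}<\beta_{2a+1}\leq\xi'_{2a'+1}$, whereas the $\xi'_j$ are increasing. It is injective because the $J_j$ are pairwise disjoint. If $(k,e')$ matches $e$, where $e=\{a,b\}$ and $e'=\{a',b'\}$ with $a<b$ and $a'<b'$, then the four requirements of matching say exactly that $h(a)=a'$ and $h(b)=b'$. So $h$ sends more than $|E_n|/4$ edges of $G_n$ to edges of $G_m$, contradicting Lemma \ref{graphs}.
\end{proof}

\section{Jointly universal families} \label{families}

\subsection{Counting embeddings}

\begin{proposition} \label{count}
  Let $Y$ be a Banach space of density at most $\aleph_1$. Then there are at most $\aleph_1$-many $A$ for which there is a tight operator from $X_A$ to $Y$.
\end{proposition}

\begin{proof}
  Fix enumerations for $Y$ as in Setting \ref{setting}. For each such $A$ choose a tight operator $T$, two countable limit points $\sigma<\delta$ of $\Gamma_T$, and ordinals $\alpha_c<\omega_1$ for $c<4$ with $\|Tx^{A,c}_{\sigma,\delta}-z_{\alpha_c}\|<\eps/2$. By Proposition \ref{compare} the map $A\mapsto(\sigma,\delta,\alpha_0,\alpha_1,\alpha_2,\alpha_3)$ is injective.
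\end{proof}

Embeddings with distortion at most $1.005$ can be scaled to be tight, so this proposition and Lemma \ref{superatomic} prove Theorem \ref{family}. For lattice embeddings we can remove the restriction on distortion by changing the norm.

\begin{proposition} \label{lattice}
  Let $Y$ be a Banach lattice of density at most $\aleph_1$. Then there are at most $\aleph_1$-many $A$ such that $Y$ contains a lattice-isomorphic copy of $X_A$.
\end{proposition}

\begin{proof}
  Fix a dense subset $Y_0$ of the positive cone of $Y$ with $|Y_0|\leq\aleph_1$. For $z\in Y_0$ and a positive integer $N$, define a seminorm on $Y$ by
  $$\|y\|_{z,N}:=\sup\{|\varphi(y)|\mid\varphi\in Y^*,\ \varphi\geq 0,\ \|\varphi\|\leq N,\ \varphi(z)\leq 1\}.$$
  Let $Y_{z,N}$ be the Banach space obtained by factoring out the null vectors and completing. We have $\|y\|_{z,N}\leq N\|y\|$, so $Y_{z,N}$ has density at most $\aleph_1$. There are at most $\aleph_1$-many of these spaces, so by Proposition \ref{count} it is enough to turn a lattice-isomorphic embedding $T:X_A\rightarrow Y$ into a tight operator into one of them.

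  Let $\eta:=\eps/2$ and $u:=T\Omega$. Take $N$ such that $\|Tf\|\geq\|f\|/N$ for all $f$, and $z\in Y_0$ with $\|z-u\|<\eta/N$. For any $\varphi$ as in the definition of the seminorm we have $|\varphi(Tf)|\leq\|f\|\varphi(u)\leq(1+\eta)\|f\|$, so $\|Tf\|_{z,N}\leq(1+\eta)\|f\|$.

  Given $p\in\Omega$, the vectors $a:=T\{p\}$ and $u-a$ are positive and disjoint, and $\|a\|\geq 1/N$. Take a positive functional $\psi$ with $\psi(a)=1$ and $\|\psi\|\leq N$. The formula $\varphi(y):=\sup_{m<\omega}\psi(y\wedge ma)$ for $y\geq 0$ defines a functional with $0\leq\varphi\leq\psi$, $\varphi(a)=1$ and $\varphi(u-a)=0$. Then $\varphi(z)\leq 1+\eta$, so $\varphi/(1+\eta)$ witnesses that $\|a\|_{z,N}\geq 1/(1+\eta)$. Since $(1+\eta)^{-2}>1-\eps$, the operator $T/(1+\eta)$ is tight as a map into $Y_{z,N}$.
\end{proof}

\subsection{Equivalents of the continuum hypothesis}

Besides Parovi\v{c}enko's theorem we need the result of Dow and Hart \cite{DH} that every continuum of weight at most $\aleph_1$ is a continuous image of the \v{C}ech--Stone remainder of $[0,\infty)$. This remainder is itself a continuum of weight $\cont$.

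\begin{proof}[Proof of Theorem \ref{main}]
  The two results just mentioned show that (a) implies (b) and (d).

  Every compact space of weight at most $\aleph_1$ is a continuous image of a zero-dimensional compact space of weight at most $\aleph_1$, so (b) implies (c) by Stone duality. A continuous surjection from $K$ onto $K'$ induces an isometric lattice embedding of $C(K')$ into $C(K)$, and the density of $C(K)$ is the weight of $K$ when $K$ is infinite. Thus (c) implies (g). A Banach space of density at most $\aleph_1$ embeds isometrically into the space of continuous functions on its dual ball, and this ball is a continuum of weight at most $\aleph_1$. So each of (c) and (d) implies (e), which trivially implies (f). All of the implications in this paragraph hold equally for jointly universal families of any given size.

  It remains to derive (a) from a family of size $\lambda<\cont$ that is jointly universal in the sense of (f) or (g). Each of the $\cont$-many spaces $X_A$ embeds into a member of the family. By Proposition \ref{count} or \ref{lattice}, each member serves for at most $\aleph_1$-many $A$. Hence $\cont\leq\lambda\cdot\aleph_1$, and so $\cont=\aleph_1$.
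\end{proof}

The Banach space clauses (e) and (f) are also equivalent to CH over the complex field. Indeed a complex Banach space is a real one of the same density, and the real $C(K_A)$ is contained in the complex one.

The theory of atomless Boolean algebras eliminates quantifiers, and every infinite Boolean algebra embeds into an atomless one of the same size. So we obtain a natural $\aleph_0$-categorical instance of the behaviour that Kojman and Shelah considered in \cite{KS}.

\begin{corollary}
  The theory of atomless Boolean algebras has a universal model of size $\aleph_1$ if and only if CH holds.
\end{corollary}

When the continuum is below $\aleph_\omega$ our lower bound is exact, and it shows that the algebra in Parovi\v{c}enko's theorem cannot be replaced by a smaller one.

\begin{corollary}
  Suppose $\aleph_1<\cont<\aleph_\omega$. Then the least size of a jointly universal family of Boolean algebras at $\aleph_1$ is $\cont$. This is also the least size of a single Boolean algebra that contains a copy of every Boolean algebra of size $\aleph_1$.
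\end{corollary}

\begin{proof}
  For $1\leq n<\omega$ the partial order $([\aleph_n]^{\aleph_1},\subseteq)$ has a cofinal subset of size at most $\aleph_n$. So an algebra of size $\aleph_n$ that contains copies of all algebras of size $\aleph_1$ has a jointly universal family of at most $\aleph_n$ subalgebras of size $\aleph_1$. The upper bounds follow by considering $\mathcal{P}(\omega)/\mathrm{fin}$, and the lower bounds follow from Theorem \ref{main}.
\end{proof}

We have not tried to optimise the constant $1.005$, but the argument does need some bound on the distortion. In Lemma \ref{reading} it is essential that a functional which has spent almost all of its norm on finitely many cells has almost none left for the others. Our proof therefore does not decide whether, in the absence of CH, a Banach space of density $\aleph_1$ can be universal for linear embeddings of arbitrary distortion. Also it distinguishes only $\cont$-many algebras, so it gives no information at the successors of singular strong limit cardinals studied in \cite{Davis} and \cite{PS}.

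\end{document}
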